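# Kakutani's theorem for nonlinear stochastic heat equations and fractional Brownian motion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the probability that a system of $d$ nonlinear stochastic heat equations hits a compact set is comparable, from above and from below, to a Riesz capacity of that set. For space-time white noise the capacity has index $d-6$. The system may be fully coupled, with bounded measurable drift and a bounded, Hölder, uniformly elliptic diffusion matrix. We prove the same theorem for Riesz-correlated noise in every space dimension, and for fractional Brownian motion with any Hurst index and any number of parameters. This determines the compact polar sets of all these fields.

## 1. Introduction

Nualart and Quer-Sardanyons [NQ] proved Gaussian density bounds for SPDEs with additive noise. Their stated motivation was potential theory, whose basic question is which sets the solution hits. We answer this question for heat equations.

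Let $K_\alpha(r)$ equal $r^{-\alpha}$ if $\alpha>0$, $1+\log^+(1/r)$ if $\alpha=0$, and $1$ if $\alpha<0$. For compact $A\subset\mathbb R^d$, put
$$\operatorname{Cap}_\alpha(A)=\Big[\inf_\nu\iint K_\alpha(|z-z'|)\,\nu(dz)\nu(dz')\Big]^{-1},$$
where $\nu$ runs over the probability measures on $A$. We write $\mathcal H_\alpha$ for Hausdorff measure and $\mathbb B(z,r)$ for closed balls. A set is *polar* if it is almost surely not hit.

### 1.1 Previously known results

Kakutani's theorem [K] says that a compact set is polar for Brownian motion exactly when its capacity vanishes. Two-sided capacity estimates were proved for the Brownian sheet by Khoshnevisan and Shi [KS], and for hyperbolic SPDEs in the plane by Dalang and E. Nualart [DN]. Those proofs use multiparameter martingales. For the fields considered here, the known upper bounds involve Hausdorff measure instead.

**Linear heat equation, white noise.** Mueller and Tribe [MT] showed that points are polar exactly when $d\ge6$. For a space-time rectangle $D$, Dalang, Khoshnevisan and E. Nualart [DKN1] proved
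$$c\operatorname{Cap}_{d-6}(A)\le P\{u(D)\cap A\ne\emptyset\}\le C\,\mathcal H_{d-6}(A).$$

**Nonlinear systems, smooth coefficients.** The papers [DKN2, DKN3] give such bounds with an arbitrarily small loss in both indices. Dalang and Pu [DP1, DP2] removed the loss from the lower bound. Dalang, D. Nualart and Pu [DNP] obtained the upper bound $C\mathcal H_{d-6}(A)$ when the coordinates of $u$ are independent, and left the coupled case open. For $d=6$, Dalang, Mueller and Xiao [DMX2] proved that almost every point is polar. The preprint of Lee and Xiao [LX] treats polarity of points in this dimension by Malliavin calculus.

**Fractional Brownian motion** $X:\mathbb R^N\to\mathbb R^d$ of index $H$. For a box $D$ away from the origin and $A\subset\mathbb B(0,R)$, the known bounds [T, X, BLX] are
$$c\operatorname{Cap}_{d-N/H}(A)\le P\{X(D)\cap A\neq\emptyset\}\le C\,\mathcal H_{d-N/H}(A).\tag{1}$$
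Points are polar when $d=N/H$ [DMX1]. Hakiki, Lee and Xiao [HLX, Introduction] record in 2026 that the determination of polar sets of Gaussian random fields remains unresolved beyond the Brownian sheet.

### 1.2 New results

Consider the $\mathbb R^d$-valued equation
$$\partial_tu=\Delta u+b(u)+\sigma(u)\dot W,\qquad t>0,\ x\in\mathcal O\subset\mathbb R^k.\tag{2}$$
The $d$ components of $\dot W$ are independent, and one of the following holds.

* **(a)** The noise is space-time white. Either $\mathcal O=\mathbb R$, or $\mathcal O=(0,1)$ with zero Dirichlet or Neumann conditions. We put $k=\beta=1$.
* **(b)** $\mathcal O=\mathbb R^k$, and the noise has covariance $\delta(t-s)|x-y|^{-\beta}$ with $0<\beta<\min(2,k)$.

Assume that $u(0,\cdot)$ and $b$ are bounded and measurable. Assume that $\sigma:\mathbb R^d\to\mathbb R^{d\times d}$ is bounded and Hölder continuous with some positive exponent, and that $\sigma\sigma^T\ge c\,\mathrm{Id}$. Let $u$ be any mild solution, on any filtered probability space, in its version that is continuous for $t>0$. Uniqueness is not needed.

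**Theorem 1.** *Let $D=[T_0,T_1]\times J$, where $0<T_0<T_1$ and $J\subset\mathcal O$ is a nondegenerate compact box. Put $Q=(4+2k)/(2-\beta)$, so that $Q=6$ in case (a). For every $R$ there are $c,C>0$ such that, for all compact $A\subset\mathbb B(0,R)$,*
$$c\operatorname{Cap}_{d-Q}(A)\le P\{u(D)\cap A\ne\emptyset\}\le C\operatorname{Cap}_{d-Q}(A).\tag{3}$$
*The same holds when $J$ is a single point, with $Q=4/(2-\beta)$.*

**Theorem 2.** *Let $X:\mathbb R^N\to\mathbb R^d$ be fractional Brownian motion of index $H\in(0,1)$, and let $D\subset\mathbb R^N\setminus\{0\}$ be a nondegenerate compact box. Then (3) holds for $X$, with $Q=N/H$.*

The upper bounds are the main new results. The one in Theorem 1 is new even for the linear equation. The lower bound in Theorem 1 is new for rough coefficients. Classical properties of capacity give the following consequences for all these fields.

* A compact set is polar if and only if $\operatorname{Cap}_{d-Q}(A)=0$.
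* If $d=Q$, every point is polar, and $\mathbb B(z,\varepsilon)$ is hit from $D$ with probability of exact order $1/\log(1/\varepsilon)$.
* If $d>Q$, every compact set of finite $\mathcal H_{d-Q}$-measure is polar. In particular, the bound of [DNP] holds for coupled systems.

### 1.3 Method

The classical proof stops Brownian motion when it first hits $A$. The expected future occupation of the equilibrium measure is then bounded below. For our fields this step fails, because at the hitting time the past may push the field away from $A$ at exactly the scales that matter.

We compensate by weighting the occupation measure. The weight is built from the local oscillations of the field and from the equilibrium measure itself. Its expected cost is controlled by the energy. An elementary inequality (Lemma 9) shows that it makes up for the loss on every path.

The density estimates come from explicit Gaussian barriers. Freezing the coefficients at the target point is the idea of Levi's parametrix method, and conditional Gaussian approximation of SPDEs goes back at least to Kohatsu-Higa [KH]. The lower bound uses the standard second moment method. Malliavin calculus is not used.

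## 2. A general theorem

Fix $k\ge0$, $\theta\in(0,1]$, $H\in(0,1)$ and $0<T_0<T_1$. Let $J\subset\mathbb R^k$ be a nondegenerate compact box; if $k=0$, it is a point of unit mass. Put
$$D=[T_0,T_1]\times J,\qquad D^+=[T_0,T_1+1]\times J,\qquad Q=\frac{1+k\theta}{H},\qquad r_j=2^{-jH}.$$
For $q=(t,x)$ and $q'=(t',x')$ in $D^+$, and a time $s\ge0$, we always write
$$\rho=\rho(q,q')=\max\big(|t-t'|,\,|x-x'|^{1/\theta}\big),\qquad h=t-s,\qquad h'=t'-s.$$
The function $\rho^\theta$ is a metric.

Let $W$ be a cylindrical Brownian motion on a separable Hilbert space $\mathcal K$, relative to a filtration $(\mathcal F_s)$ satisfying the usual conditions. Define
$$M_s(q)=X^0(q)+\int_0^sB_r(q)\,dr+\int_0^s\Sigma_r(q)\,dW_r,\qquad X(q)=M_t(q).$$
Here $X^0$ is deterministic. The processes $B_s(q)\in\mathbb R^d$ and $\Sigma_s(q):\mathcal K\to\mathbb R^d$ are predictable, jointly measurable with $q$, and zero for $s\ge t$. Norms of matrices and operators are Hilbert–Schmidt norms.

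The following hypotheses concern $h>0$. They involve deterministic constants $C$, $\eta>H$ and $\gamma\in(0,1]$.

**(H1)** $\|\Sigma_s(q)\|\le Ch^{H-1/2}$ and $|B_s(q)|\le Ch^{H-1+\gamma}$.

**(H2)** $|X^0(q)-X^0(q')|\le C\rho^\eta$, and for $h\ge2\rho$,
$$h^{1/2}\|\Sigma_s(q)-\Sigma_s(q')\|+h\,|B_s(q)-B_s(q')|\le Ch^H(\rho/h)^\eta.$$

**(H3)** There is a bounded, $\gamma$-Hölder, symmetric and uniformly positive definite matrix function $S$ on $\mathbb R^d$ such that, for all $m\ge1$,
$$\big\|h^{1-2H}\Sigma_s(q)\Sigma_s(q)^*-S(X(q))\big\|_{L^m}\le C(\sqrt m\,h^H)^\gamma .$$

**(H4)** For $0<h,h'\le2\rho$, $\ \|\Sigma_s(q)\Sigma_s(q')^*\|\le C(hh')^{H-1/2}(hh'/\rho^2)^\gamma$.

**Theorem 3.** *Under (H1)–(H3), for all compact $A\subset\mathbb R^d$,*
$$P\{X(D)\cap A\neq\emptyset\}\le C\operatorname{Cap}_{d-Q}(A).$$
*If (H4) also holds, this probability is at least $c_R\operatorname{Cap}_{d-Q}(A)$ for compact $A\subset\mathbb B(0,R)$.*

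We assume (H1)–(H3) through Section 6. Unless indicated otherwise, constants depend only on the data in the hypotheses.

Say that a random variable $\xi$ has *size $v$ given $\mathcal G$* if $E[e^{\xi^2/v^2}\mid\mathcal G]\le2$. We use three standard facts.

* Sizes add, and the maximum of $n$ variables of size $v$ has size $Cv\sqrt{\log 2n}$.
* Up to constants, unconditional size $v$ is equivalent to $\|\xi\|_{L^m}\le v\sqrt m$ for all $m\geq 1$.
* Suppose a continuous semimartingale on $[s_1,s_2]$ has quadratic variation at most $v^2$ and drift of total variation at most $v$, with $v$ deterministic. Then its maximal displacement has size $Cv$ given $\mathcal F_{s_1}$.

In particular, by (H1),
$$\sup_{r\ge s}|M_r(q)-M_s(q)|\ \text{ has size }Ch^H\text{ given }\mathcal F_s.\tag{4}$$
For a time interval $I$, put
$$v_I(q,q')=\Big(\int_I\|\Sigma_s(q)-\Sigma_s(q')\|^2ds\Big)^{1/2}+\int_I|B_s(q)-B_s(q')|\,ds .$$
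Use (H2) where $h\ge2\rho$ and (H1) elsewhere. Since $\eta>H$, this gives
$$v_{[0,\infty)}(q,q')\le C\rho^H,\quad\text{so that}\quad\sup_s|M_s(q)-M_s(q')|\text{ has size }C\rho^H.\tag{5}$$
By Kolmogorov's criterion we may take $M_s(q)$ jointly continuous in $(s,q)$. Note that (4) and (5) use only (H1) and (H2).

## 3. Gaussian barriers

Fix $q\in D^+$ and $z\in\mathbb R^d$. For $s<t$, define
$$Y_s=h^{-H}S(z)^{-1/2}(M_s(q)-z),\qquad \phi_s(q,z)=h^{-Hd}e^{-H|Y_s|^2}.$$
Put $\phi_s=0$ for $t\le s\le\infty$. Define also
$$\tilde S_s=h^{1-2H}S(z)^{-1/2}\Sigma_s\Sigma_s^*S(z)^{-1/2},\qquad \tilde B_s=h^{1-H}S(z)^{-1/2}B_s,\qquad e_s=\|\tilde S_s-\mathrm{Id}\|+|\tilde B_s|.$$
By (H1), $e_s\le C_0$ for a constant $C_0\ge1$.

Let $\delta=\gamma H/2$. For a parameter $h_0\in(0,1\wedge T_0]$, set
$$V_s=8(d+1)C_0\,h^{-1}(1+|Y_s|^2)\,\mathbf 1\big\{h\le h_0,\ e_s>\tfrac14(h/h_0)^\delta\big\}.$$

**Lemma 4.** *For each $c'>0$ there are $c,C>0$, independent of $q,z,s,h_0$, such that*
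$$\big\|h^{-Hd}e^{-c'|Y_s|^2}V_s\big\|_{L^2}\le C\exp\big(-c(hh_0)^{-H}\big).$$

*Proof.* By (H1), (H3), (4) and the Hölder continuity of $S$,
$$e_s\le C\big(h^H(|Y_s|+U_s)\big)^\gamma$$
for a variable $U_s\ge0$ of size $C$. So $V_s\neq0$ forces $\max(|Y_s|,U_s)\ge c(hh_0)^{-H/2}$.

If $|Y_s|$ is this large, the factor $e^{-c'|Y_s|^2/2}$ gives the required decay. The event that $U_s$ is this large has probability at most $2\exp(-c(hh_0)^{-H})$. The remaining factor $h^{-Hd-1}\le(hh_0)^{-Hd-1}$ is absorbed by decreasing $c$. ∎

For $\epsilon=\epsilon(h)=\lambda h^\delta$, define
$$g^\pm_s=h^{-Hd}\exp\Big(\pm\frac{(4d+1)\epsilon}{\delta}-\frac{H|Y_s|^2}{1\pm\epsilon}\Big),\qquad Z_s=\frac{2HY_s}{1\pm\epsilon}.$$
For $g^+$ we allow any $\lambda\ge2C_0h_0^{-\delta}$ and all $h\in(0,t]$. For $g^-$ we take $\lambda=\frac12h_0^{-\delta}$ and $h\in(0,h_0]$. Clearly $g^-\le\phi\le g^+$.

**Lemma 5.** *In both cases,*
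$$dg^\pm_s=g^\pm_s\big(\mathcal L_s\,ds-h^{-H}Z_s\cdot S(z)^{-1/2}\Sigma_s\,dW_s\big),\qquad\text{with}\qquad \pm\mathcal L_s\le V_s-\frac{\epsilon|Z_s|^2}{4h}.$$

*Proof.* Put $\kappa=1\pm\epsilon\ge\frac12$. Itô's formula gives the stated differential, with
$$h\mathcal L=H\Big(d-\frac{\operatorname{tr}\tilde S}{\kappa}\Big)\mp(4d+1)\epsilon+\frac12Z\cdot(\tilde S-\kappa\,\mathrm{Id})Z\mp\frac{\delta\epsilon}{4H}|Z|^2-Z\cdot\tilde B .$$
The first term has absolute value at most $2d(\epsilon+e_s)$. The last has absolute value at most $\frac12|\tilde B|(1+|Z|^2)$. Therefore
$$\pm h\mathcal L\le(e_s-\epsilon)\big(2d+1+\tfrac12|Z|^2\big).$$
If $V_s=0$, our choices of $\lambda$ give $e_s\le\epsilon/2$, and the claim follows. If $V_s\ne0$, use $e_s\le C_0$ and $|Z|\le4|Y|$. ∎

In the rest of this section and in Sections 4 and 5, take $h_0=1\wedge T_0$, $\lambda=2C_0h_0^{-\delta}$ and $g=g^+$. Extend $g$ by zero to $t\le s\le\infty$. For $s<t$ we have
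$$\phi_s\le g_s\le Ch^{-Hd}e^{-c|Y_s|^2}.$$
By Lemma 4, $\mathcal R=\int_0^tg_sV_s\,ds$ satisfies $\|\mathcal R\|_{L^2}\le C$.

The martingale part of $g$ has bounded quadratic variation on each interval $[0,t-\varepsilon]$. Apply optional stopping there, use $g\ge0$, and let $\varepsilon\downarrow0$. For every stopping time $\tau$ and every $s<t$, we obtain
$$E[g_{\tau\vee s}\mid\mathcal F_s]\le g_s+E[\mathcal R\mid\mathcal F_s],\qquad\text{and hence}\qquad E\phi_\tau\le Eg_\tau\le C.\tag{6}$$

We shall also need wider Gaussians. For each $c>0$,
$$h^{-Hd}e^{-c|M_s(q)-z|^2/h^{2H}}\le C_c\int_{\mathbb R^d}\phi_s(q,z+h^Hv)\,e^{-c|v|^2/2}\,dv.\tag{7}$$
To see this, restrict the integral to the unit ball about $h^{-H}(M_s(q)-z)$. By (6), the left side of (7) has bounded expectation.

## 4. A weighted estimate at stopping times

**Lemma 6.** *Let $0\le s_1\le s_2<t$ with $t-s_1\le2^n(t-s_2)$. Let $\Psi\ge0$ be $\mathcal F_{s_2}$-measurable, with $E[\Psi^2\mid\mathcal F_{s_1}]\le2^n$. Then $E[\Psi\phi_\tau(q,z)]\le C_n$ for every stopping time $\tau$.*

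*Proof.* Put $g^*=\sup_{[s_1,s_2]}g$. Split according to whether $\tau\le s_1$, $s_1<\tau\le s_2$, or $\tau>s_2$. In the first case condition on $\mathcal F_{s_1}$. In the last, use (6) at $s_2$. This gives
$$E[\Psi g_\tau]\le2^{n/2}Eg_\tau+E[\Psi g^*]+E[\Psi\mathcal R].$$
The first and third terms are at most $C_n$.

For the second, put $\ell=t-s_1$ and $U=\ell^{-H}\sup_{s\ge s_1}|M_s(q)-M_{s_1}(q)|$. For all sufficiently small $c>0$,
$$g^*\le C_n\,\ell^{-Hd}e^{-c|M_{s_1}(q)-z|^2/\ell^{2H}}\,e^{2cU^2}.$$
By (4) and Cauchy–Schwarz, $E[\Psi e^{2cU^2}\mid\mathcal F_{s_1}]\le C_n$ when $c$ is small. Now apply (7) and (6). ∎

For $j\ge0$, let $\mathcal B_j(q)=\{p\in D^+:\rho(p,q)^\theta\le2\cdot2^{-j\theta}\}$. Define the normalized oscillation
$$O_j(q)=r_j^{-1}\sup_{s\le t}\ \sup_{p,p'\in\mathcal B_j(q)}|M_s(p)-M_s(p')|.$$

**Lemma 7.** *Put $t_l=(1-2^{-l})t$ for $l\ge0$. There are a constant $C_*$ and probability weights $(\pi_m)_{m\in\mathbb Z}$, independent of $q$ and $j$, such that*
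$$O_j(q)^2\le C_*\Big(1+\sum_m\pi_m\zeta_{j+m,j}^2\Big).$$
*Here $\zeta_{l,j}=0$ for $l<0$. For $l\ge0$, $\zeta_{l,j}$ is $\mathcal F_{t_{l+1}}$-measurable and has size $1$ given $\mathcal F_{t_l}$.*

*Proof.* Let $I_l=[t_l,t_{l+1}]$ and $\gamma_1=\min(\eta-H,H/4)$. For $p,p'\in\mathcal B_j(q)$ and $\rho=\rho(p,p')$, we claim that
$$v_{I_l}(p,p')\le Cr_j\,2^{-\gamma_1|l-j|}\,(2^j\rho)^{H/2}.\tag{8}$$
Write $t_p$ for the time coordinate of $p$, and fix a large constant $j_1$.

If $l<j-j_1$, then on $I_l$ the quantity $t_p-s$ is comparable to $2^{-l}$ and is at least $2\rho$. Hence (H2) gives $v_{I_l}\le C2^{-lH}(2^l\rho)^\eta$, which implies (8).

If $l\ge j-j_1$, then $t_p-s\le C2^{-j}$ on $I_l$, and $|I_l|\le C2^{-l}$. By (H1), $\int_{I_l}\|\Sigma_s(p)\|^2ds$ is at most $C2^{-2lH}$ when $H\le\frac12$, and at most $C2^{-l}2^{-j(2H-1)}$ when $H>\frac12$. Also $\int_{I_l}|B_s(p)|\,ds\le C2^{-lH}$. The same bounds hold for $p'$. So $v_{I_l}\le Cr_j2^{-H(l-j)/2}$. The geometric mean of this bound and (5) gives (8).

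Let $\xi_{l,j}$ be the supremum, over $s\in I_l$ and $p,p'\in\mathcal B_j(q)$, of
$$\big|(M_s-M_{t_l})(p)-(M_s-M_{t_l})(p')\big|.$$
Chain along nets of $\mathcal B_j(q)$ of $\rho$-mesh $2^{-j-v}$, $v\ge0$. Generation $v$ has at most $C2^{Cv}$ links. By (8), each link has size $Cr_j2^{-\gamma_1|l-j|}2^{-vH/2}$ given $\mathcal F_{t_l}$. Since $\sum_v\sqrt{v+1}\,2^{-vH/2}<\infty$, the variable $\xi_{l,j}$ has size $Cr_j2^{-\gamma_1|l-j|}$ given $\mathcal F_{t_l}$. Let $\zeta_{l,j}$ be $\xi_{l,j}$ divided by this number.

Finally, $O_j(q)\le C+r_j^{-1}\sum_l\xi_{l,j}$, where the constant accounts for $X^0$. Take $\pi_m$ proportional to $2^{-\gamma_1|m|}$ and apply Cauchy–Schwarz. ∎

**Proposition 8.** *There is $c_1>0$, **independent of $n$**, with the following property. For all $n\ge1$, $i\ge0$, $z\in\mathbb R^d$, all $q,q'\in D^+$ with $t'\le t$, and all stopping times $\tau$,*
$$E\Big[\phi_\tau(q,z)\exp\Big(c_1\sum_{j=i}^{i+n-1}O_j(q')^2\Big)\Big]\le C_n .$$

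*Proof.* Apply Lemma 7 at $q'$, and take $c_1=1/(2C_*)$. By Jensen's inequality, the exponential is at most
$$e^{n/2}\sum_m\pi_m\Psi_m,\qquad\text{where}\qquad\Psi_m=\exp\Big(\frac12\sum_{j=i}^{i+n-1}\zeta_{j+m,j}^2\Big).$$
The factors of $\Psi_m$ belong to consecutive time intervals, which lie between $s_1=t'_{(i+m)^+}$ and $s_2=t'_{(i+m+n)^+}$. So $\Psi_m$ is $\mathcal F_{s_2}$-measurable, and successive conditioning gives $E[\Psi_m^2\mid\mathcal F_{s_1}]\le2^n$.

Since $t'-s_1\le2^n(t'-s_2)$ and $t\ge t'$, we also have $t-s_1\le2^n(t-s_2)$. Apply Lemma 6 to each $\Psi_m$. ∎

## 5. The upper bound

The following inequality is what allows the weights to compensate for large oscillations.

**Lemma 9.** *Let $w_1,\dots,w_L\ge0$ and $\Lambda_1,\dots,\Lambda_L>0$. Put $\Pi_i=1+\sum_{l\le i}w_l\Lambda_l^2$. Then*
$$\sum_i\frac{w_i\Pi_i}{\Lambda_i}\ge\Big(\sum_iw_i\Big)^{3/2}.$$

*Proof.* With $\Pi_0=1$, we have $\sum_iw_i\Lambda_i^2/\Pi_i^2\le\sum_i(\Pi_{i-1}^{-1}-\Pi_i^{-1})\le1$. Now apply Hölder's inequality to
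$$w_i=(w_i\Pi_i/\Lambda_i)^{2/3}\,(w_i\Lambda_i^2/\Pi_i^2)^{1/3}.\qquad∎$$

We now prove the upper bound in Theorem 3. We may assume that $A\neq\emptyset$ and $d\ge Q$, since otherwise it is trivial.

### Step 1: An equilibrium measure

For an integer $L\ge1$, consider the continuous kernel $K^L(r)=K_{d-Q}(r\vee r_L)$. Let $\nu_L$ minimize its energy among probability measures on $A$, and let $\mathcal E_L$ be the minimum. Taking a weak limit point of $(\nu_L)$ and using monotone convergence shows that $\mathcal E_L\uparrow1/\operatorname{Cap}_{d-Q}(A)$.

Put $\mu=\nu_L/\mathcal E_L$, which has total mass $|\mu|=1/\mathcal E_L$. It suffices to prove
$$P\{X(D)\cap A\ne\emptyset\}\le C|\mu|\tag{9}$$
with $C$ independent of $A$ and $L$.

The $K^L$-energy of $\mu$ equals $|\mu|$. Varying $\nu_L$ towards a point mass gives $\int K^L(|z_0-z|)\,\mu(dz)\ge1$ for every $z_0\in A$. We also have the elementary bounds
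$$c\sum_{i=1}^Lr_i^{Q-d}\mathbf 1_{\{r\le2r_i\}}\le K^L(r)\le C\Big(1+\sum_{i=1}^Lr_i^{Q-d}\mathbf 1_{\{r\le r_i\}}\Big).$$

Define
$$w_i(z)=r_i^{Q-d}\mu(\mathbb B(z,r_i)),\qquad\tilde w_i(z)=r_i^{Q-d}\mu(\mathbb B(z,2r_i)).$$
If $|\mu|$ exceeds a fixed small constant, (9) is trivial. Otherwise the preceding facts give
$$\sum_{i=1}^Lw_i(z_0)\ge c\quad\text{for all }z_0\in A,\qquad\qquad\sum_{i=1}^L\int\tilde w_i\,d\mu\le C|\mu|.\tag{10}$$

### Step 2: The first hit

Let $\tau=\inf\{s\in[T_0,T_1]:X(\{s\}\times J)\cap A\neq\emptyset\}$, with $\inf\emptyset=\infty$. This is a stopping time, because the distance from $X(\{s\}\times J)$ to $A$ is continuous and adapted.

On $\{\tau<\infty\}$, choose $p=(\tau,y)\in D$ such that $z_0:=X(p)=M_\tau(p)$ lies in $A$. This choice is used only in pathwise inequalities, so it need not be measurable. For $j\ge1$, put
$$\mathcal C_j=\{(t,x)\in D^+:\ 2^{-j-1}<t-\tau\le2^{-j},\ |x-y|\le2^{-j\theta}\},$$
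$$o_j=r_j^{-1}\sup_{q\in\mathcal C_j}|M_\tau(q)-z_0|.$$
The sets $\mathcal C_j$ are disjoint, and $\mathcal C_j$ has Lebesgue measure at least $cr_j^Q$.

Suppose that $i\le j<i+n$, $q\in\mathcal C_j$ and $z\in\mathbb B(z_0,r_i)$. Then $|M_\tau(q)-z|\le r_j(o_j+2^n)$. Therefore
$$\phi_\tau(q,z)\ge r_j^{-d}\exp\big(-C_1(o_j^2+4^n)\big),\tag{11}$$
where $C_1$ does not depend on $n$. **Now fix $n$ so large that $c_1n\ge2C_1$.**

Let $j(i)$ minimize $o_j$ over $i\le j<i+n$, and put $\Lambda_i=\exp(C_1o_{j(i)}^2)$. By the choice of $n$,
$$\Lambda_i^2\le\exp\Big(c_1\sum_{j=i}^{i+n-1}o_j^2\Big).\tag{12}$$

### Step 3: The weight

Let $J_l$ be a fixed maximal $2^{-l\theta}$-separated subset of $J$. For $q=(t,x)\in D^+$, define the deterministic set
$$\mathcal N_i(q)=\big\{(t-m2^{-i-n},x')\in D^+:\ m\in\{0,\dots,2^n\},\ x'\in J_{i+n},\ |x'-x|\le2\cdot2^{-i\theta}\big\}.$$
Its cardinality is bounded, and its points have time coordinate at most $t$. Set
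$$\Theta_i(q)=\sum_{q'\in\mathcal N_i(q)}\exp\Big(c_1\sum_{j=i}^{i+n-1}O_j(q')^2\Big),\qquad \Pi(q,z)=1+\sum_{i=1}^L\tilde w_i(z)\,\Theta_i(q),$$
and
$$\mathcal Y=\int_{D^+}\int\phi_\tau(q,z)\,\Pi(q,z)\,\mu(dz)\,dq .$$
By (6), Proposition 8 and (10),
$$E\mathcal Y\le C\Big(|\mu|+\sum_{i=1}^L\int\tilde w_i\,d\mu\Big)\le C|\mu|.\tag{13}$$

### Step 4: $\mathcal Y\ge c$ on $\{\tau<\infty\}$

Let $q\in\mathcal C_j$ and $1\le l\le j$. Then $0<t-\tau\le2^{-l}$ and $|x-y|\le2^{-l\theta}$. So some $q'\in\mathcal N_l(q)$ satisfies
$$\tau\le t'\le\tau+2^{-l-n},\qquad|x'-y|\le2^{-(l+n)\theta}.$$
For $l\le j'<l+n$, the set $\mathcal B_{j'}(q')$ contains both $p$ and $\mathcal C_{j'}$. Hence $O_{j'}(q')\ge o_{j'}$, and (12) gives
$$\Theta_l(q)\ge\Lambda_l^2\qquad(q\in\mathcal C_j,\ l\le j).\tag{14}$$

Consider the regions $\mathcal C_{j(i)}\times\mathbb B(z_0,r_i)$ for $1\le i\le L$. Each point belongs to at most $n$ of them.

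Let $(q,z)$ lie in the $i$-th region, and let $l\le i$. Then $\mathbb B(z,2r_l)\supset\mathbb B(z_0,r_l)$, so $\tilde w_l(z)\ge w_l(z_0)$. Together with (14), this gives
$$\Pi(q,z)\ge\Pi_i:=1+\sum_{l\le i}w_l(z_0)\Lambda_l^2 .$$
Now use (11) and $r_{j(i)}^{Q-d}\ge r_i^{Q-d}$, followed by Lemma 9 and (10):
$$\mathcal Y\ge c\sum_{i=1}^Lr_{j(i)}^{Q-d}\,\mu(\mathbb B(z_0,r_i))\,\frac{\Pi_i}{\Lambda_i}\ \ge\ c\sum_{i=1}^L\frac{w_i(z_0)\Pi_i}{\Lambda_i}\ \ge\ c\Big(\sum_{i=1}^Lw_i(z_0)\Big)^{3/2}\ge c'.$$
The constant $c'>0$ is deterministic. Markov's inequality and (13) give (9). ∎

## 6. The lower bound

Constants may now depend on $R$. By shrinking $D$, we may assume that $\rho\le1\wedge T_0$ on $D\times D$. For $0<\bar h\le h_0$, put
$$F_{\bar h}(q,z)=\phi_{t-\bar h}(q,z)\exp\Big(-\int_0^{t-\bar h}V_s\,ds\Big).$$

**Lemma 10.** *One can choose $h_0$ and $c>0$ so that $EF_{\bar h}(q,z)\ge c$ for all $\bar h\le h_0$, $q\in D$ and $|z|\le R$.*

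*Proof.* We have $V_s=0$ for $s<t-h_0$. By Lemma 5, the drift of $g_s^-\exp(-\int_0^sV)$ on $[t-h_0,t)$ is at least $-2\phi_sV_s$. So Lemma 4 gives
$$EF_{\bar h}(q,z)\ge c\,E\exp\big(-C_2h_0^{-2H}|M_{t-h_0}(q)-z|^2\big)-C\exp\big(-c_2h_0^{-2H}\big),$$
with all constants independent of $h_0$.

Fix $r_*>0$ with $9C_2r_*^2\le c_2/2$. Suppose that $P\{|X(q)-z|\le2r_*\}\ge a>0$. By (4), $P\{|M_{t-h_0}(q)-z|\le3r_*\}\ge a/2$ when $h_0$ is small. For small $h_0$, the first term above then dominates the second. This proves:

$(*)$ For each $a>0$ there are $h_0,c>0$ such that $P\{|X(q)-z|\le2r_*\}\ge a$ implies $EF_{\bar h}(q,z)\ge c$ for all $\bar h\le h_0$.

It remains to find one $a$ that works for all $q\in D$ and $|z|\le R$. Suppose that $P\{|X(q)-z|\le r_*\}\ge a$ and $|z'-z|\le r_*/2$. Then $(*)$ applies at every point of $\mathbb B(z',r_*/2)$. So the variable
$$\int_{\mathbb B(z',r_*/2)}\phi_{t-\bar h}(q,v)\,dv$$
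has expectation bounded below as $\bar h\to0$. It is bounded by a constant, and it tends to zero on $\{|X(q)-z'|>r_*\}$. Hence $P\{|X(q)-z'|\le r_*\}\ge a'$, where $a'>0$ depends only on $a$.

Since $E|X(q)|\le C$, some ball of radius $r_*$ with centre in a fixed bounded set has probability bounded below, uniformly in $q$. A bounded number of the steps just described reaches every $z\in\mathbb B(0,R)$. Apply $(*)$ once more. ∎

Fix this $h_0$, and assume (H4).

**Lemma 11.** *For $q,q'\in D$ and $\ell=\max(\rho(q,q'),\bar h)$,*
$$E\big[F_{\bar h}(q,z)F_{\bar h}(q',z')\big]\le C\ell^{-Hd}\exp\big(-c|z-z'|^2/\ell^{2H}\big).$$

*Proof.* Assume $t'\le t$, and put $s_0=t'-\ell\ge0$. Let $g$ and $g'$ be the upper barriers for $(q,z)$ and $(q',z')$ with $\epsilon(h)=C_3(h/\ell)^\delta$. Since $\ell\le1$, any constant $C_3\ge2C_0h_0^{-\delta}$ is admissible.

Stop $g_s\exp(-\int_{s_0}^sV)$ at time $t-\bar h$, and stop its primed counterpart at time $t'-\bar h$. By Lemma 5, each is a supermartingale for $s\ge s_0$. We claim that their product is also one if $C_3$ is large.

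The two processes run simultaneously only when $\ell=\rho$, and then $h,h'\le2\rho$. By Lemma 5 and (H4), the drift of the product, divided by the product, is at most
$$-\frac{\epsilon(h)|Z|^2}{4h}-\frac{\epsilon(h')|Z'|^2}{4h'}+C\frac{|Z||Z'|}{\sqrt{hh'}}\Big(\frac{hh'}{\rho^2}\Big)^\gamma .$$
The sum of the first two terms is at most
$$-\frac{C_3}2\,\frac{|Z||Z'|}{\sqrt{hh'}}\Big(\frac{hh'}{\rho^2}\Big)^{\delta/2}.$$
Since $\delta/2\le\gamma$, the claim follows.

The expectation in the lemma is therefore at most $E[g_{s_0}g'_{s_0}]$. Write $M=M_{s_0}(q)$ and $M'=M_{s_0}(q')$. Both $t-s_0$ and $t'-s_0$ lie in $[\ell,2\ell]$. So, for all small $c>0$,
$$g_{s_0}g'_{s_0}\le C\ell^{-2Hd}\exp\big(-c\,\ell^{-2H}(|M-z|^2+|M'-z'|^2)\big).$$
Moreover,
$$|M-z|^2+|M'-z'|^2\ge\tfrac12|M-z|^2+\tfrac16|z-z'|^2-\tfrac12|M-M'|^2 .$$
Choose $j\ge0$ with $2^{-j-1}<\ell\le2^{-j}$. Then $|M-M'|\le2\ell^HO_j(q)$. Take $2c\le c_1$, and apply (7) and Proposition 8 with $n=1$ and $\tau=s_0$. ∎

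To finish the proof of Theorem 3, let $\nu$ be a probability measure on $A$ with finite $K_{d-Q}$-energy $\mathcal E(\nu)$. Put
$$\Xi_{\bar h}=\int_D\int F_{\bar h}(q,z)\,\nu(dz)\,dq .$$
Lemma 10 gives $E\,\Xi_{\bar h}\ge c$. For fixed $q$, the set of $q'$ with $2^{-j-1}<\ell\le2^{-j}$ has measure at most $Cr_j^Q$. So Lemma 11 gives
$$E\,\Xi_{\bar h}^2\le C\iint\sum_{j\ge0}r_j^{Q-d}e^{-c|z-z'|^2/r_j^2}\,\nu(dz)\nu(dz')\le C\mathcal E(\nu).$$

On the event $\{X(D)\cap A=\emptyset\}$, joint continuity of $M$ implies that $\Xi_{\bar h}\to0$ as $\bar h\to0$. Uniform integrability and Cauchy–Schwarz now give
$$c^2\le C\,\mathcal E(\nu)\,P\{X(D)\cap A\neq\emptyset\}.$$
Optimizing over $\nu$ proves Theorem 3. ∎

## 7. Proofs of Theorems 1 and 2

### 7.1 Heat equations

Take $H=(2-\beta)/4$ and $\theta=\eta=\frac12$. Then $\eta>H$ and $Q=(4+2k)/(2-\beta)$. Let $\alpha_0\in(0,1]$ be a Hölder exponent of $\sigma$, and put $\gamma=\min(\alpha_0,\beta/4)$.

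Let $\mathfrak H$ be the spatial Hilbert space of the noise. Its inner product is $\int ff'$ in case (a), and $\iint f(y)f'(y')|y-y'|^{-\beta}dy\,dy'$ in case (b). In both cases $|\langle f,f'\rangle|\le\langle|f|,|f'|\rangle$.

Let $G$ be the heat kernel of $\mathcal O$. The mild form of (2) is the representation of Section 2, with $\mathcal K=\mathfrak H^d$ and
$$X^0(q)=\int G_t(x,y)u(0,y)\,dy,\qquad B_s(q)=\int G_h(x,y)b(u(s,y))\,dy,\qquad \Sigma_s(q)=G_h(x,\cdot)\,\sigma(u(s,\cdot)).$$

Let $\Gamma_h(x)=(4\pi h)^{-k/2}e^{-|x|^2/(4h)}$. For bounded times, and for $x,x'$ in a compact subset of $\mathcal O$, we have
$$0\le G_h(x,y)\le C\,\Gamma_h(x-y),\tag{15}$$
$$|G_h(x,y)-G_{h'}(x',y)|\le C(\rho/h)^{1/2}\,\Gamma_{4h}(x-y)\qquad(h\ge2\rho),\tag{16}$$
$$\langle\Gamma_h(x-\cdot),\Gamma_{h'}(x'-\cdot)\rangle\le C\,(h+h'+|x-x'|^2)^{-\beta/2},\tag{17}$$
$$h^{\beta/2}\|G_h(x,\cdot)\|_{\mathfrak H}^2=c_\beta+O(h^{1/2}),\qquad c_\beta>0.\tag{18}$$
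On $\mathbb R^k$ these follow from the mean value theorem, the semigroup property and scaling. On $(0,1)$ they follow by applying the same estimates to each term of the series given by the method of images.

Since $2H-1=-\beta/2$, the bounds (15)–(17) give (H1) and (H2). Since $h+h'\ge|t-t'|$, they also give
$$\|\Sigma_s(q)\Sigma_s(q')^*\|\le C\rho^{-\beta/2}=C(hh')^{H-1/2}(hh'/\rho^2)^{\beta/4},$$
which implies (H4).

For (H3), take $S=c_\beta\sigma\sigma^T$. For all $s<t$ and $y\in\mathcal O$,
$$\|\sigma(u(s,y))-\sigma(u(q))\|_{L^m}\le C\big(\sqrt m\,(h+|x-y|^2)^H\big)^{\alpha_0}.$$
When $(s,y)$ is close to $q$, this follows from (5) on a slightly larger box. Otherwise it follows from the boundedness of $\sigma$. We also have
$$(h+|x-y|^2)^{H\alpha_0}\,\Gamma_h(x-y)\le Ch^{H\alpha_0}\,\Gamma_{2h}(x-y).$$
In the integral defining $h^{\beta/2}\Sigma_s(q)\Sigma_s(q)^*$, replace each of the two factors $\sigma(u(s,\cdot))$ by $\sigma(u(q))$. By Minkowski's inequality, (15) and (17), the error in $L^m$ is at most $C(\sqrt m\,h^H)^{\alpha_0}$. Now (18) gives (H3).

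Theorem 3 yields (3). If $x$ is held fixed, the same hypotheses hold with no space parameter. Theorem 3 then applies with $Q=1/H=4/(2-\beta)$. ∎

### 7.2 Fractional Brownian motion

The lower bound is the known one in (1). For the upper bound, a finite covering and the invariance of the law under orthogonal maps reduce us to $D=[T_0,T_1]\times J$ with $T_0>0$. Take $k=N-1$ and $\theta=\eta=1$, so that $Q=N/H$.

We use a moving average that is causal in the first coordinate. Let $P_h$ be the Poisson kernel on $\mathbb R^k$, with Fourier transform $e^{-h|\xi|}$; if $k=0$, put $P_h=1$. Define
$$\Phi(h,y)=\mathbf 1_{\{h>0\}}\,h^{H+N/2-1}P_h(y).$$
By Plancherel's theorem and scaling,
$$\|\Phi(h,\cdot)\|_{L^2}=c\,h^{H-1/2},\qquad\|\nabla_{h,y}\Phi(h,\cdot)\|_{L^2}\le Ch^{H-3/2}.\tag{19}$$
So each coordinate of the following field is a well-defined white-noise integral:
$$X(q)=\int_{\mathbb R^N}\big(\Phi(q-p)-\Phi(-p)\big)\,W(dp).$$

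For $k=0$, this is the Mandelbrot–Van Ness representation. For $k\ge1$, the Fourier transform of $\Phi$ at $(\xi_0,\xi)$, with $\xi\ne0$, is a constant times $(|\xi|+i\xi_0)^{-H-N/2}$. Its squared modulus is a constant times $|(\xi_0,\xi)|^{-2H-N}$. Hence $E|X(q)-X(q')|^2=c|q-q'|^{2H}$. After multiplying $\Phi$ by a constant, $X$ is fractional Brownian motion.

The noise at positive times contributes $\Sigma_s(q)=\Phi(h,x-\cdot)\,\mathrm{Id}$. By (19), this term satisfies (H1) and (H2), and $h^{1-2H}\Sigma_s\Sigma_s^*$ is a constant positive definite matrix $S$.

The noise at negative times contributes an independent Wiener integral of a function $f_q$. By (19), the map $q\mapsto f_q$ is Lipschitz from $D^+$ into $L^2$. Without changing the law of $X$, we may write this contribution as
$$\sqrt{2/T_0}\int_0^{T_0/2}\langle f_q,dW'_s\rangle,$$
where $W'$ is an independent cylindrical Brownian motion. This adds to $\Sigma_s(q)$ a component that is bounded, Lipschitz in $q$, and zero unless $h\ge T_0/2$. So (H1)–(H3) still hold, with $B=0$ and $X^0=0$. Theorem 3 completes the proof. ∎

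## References

[BLX] H. Biermé, C. Lacaux, Y. Xiao, *Hitting probabilities and the Hausdorff dimension of the inverse images of anisotropic Gaussian random fields*, Bull. London Math. Soc. 41 (2009).

[DKN1] R. C. Dalang, D. Khoshnevisan, E. Nualart, *Hitting probabilities for systems of non-linear stochastic heat equations with additive noise*, ALEA 3 (2007).

[DKN2] R. C. Dalang, D. Khoshnevisan, E. Nualart, *Hitting probabilities for systems of non-linear stochastic heat equations with multiplicative noise*, Probab. Theory Related Fields 144 (2009).

[DKN3] R. C. Dalang, D. Khoshnevisan, E. Nualart, *Hitting probabilities for systems of non-linear stochastic heat equations in spatial dimension $k\ge1$*, arXiv:1206.7003.

[DMX1] R. C. Dalang, C. Mueller, Y. Xiao, *Polarity of points for Gaussian random fields*, Ann. Probab. 45 (2017).

[DMX2] R. C. Dalang, C. Mueller, Y. Xiao, *Polarity of almost all points for systems of nonlinear stochastic heat equations in the critical dimension*, Ann. Probab. 49 (2021).

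[DN] R. C. Dalang, E. Nualart, *Potential theory for hyperbolic SPDEs*, Ann. Probab. 32 (2004).

[DNP] R. C. Dalang, D. Nualart, F. Pu, *Sharp upper bounds on hitting probabilities for the solution to the stochastic heat equation on the line*, arXiv:2508.11859.

[DP1] R. C. Dalang, F. Pu, *Optimal lower bounds on hitting probabilities for non-linear systems of stochastic fractional heat equations*, arXiv:1810.05386.

[DP2] R. C. Dalang, F. Pu, *Optimal lower bounds on hitting probabilities for stochastic heat equations in spatial dimension $k\ge1$*, arXiv:1811.12757.

[HLX] Y. Hakiki, C. Y. Lee, Y. Xiao, *Polarity of points for Gaussian random fields in critical dimension*, arXiv:2604.08129.

[K] S. Kakutani, *Two-dimensional Brownian motion and harmonic functions*, Proc. Imp. Acad. Tokyo 20 (1944).

[KH] A. Kohatsu-Higa, *Lower bounds for densities of uniformly elliptic random variables on Wiener space*, Probab. Theory Related Fields 126 (2003).

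[KS] D. Khoshnevisan, Z. Shi, *Brownian sheet and capacity*, Ann. Probab. 27 (1999).

[LX] C. Y. Lee, Y. Xiao, *Polarity of points for systems of nonlinear stochastic heat equations in the critical dimension*, arXiv:2305.18853.

[MT] C. Mueller, R. Tribe, *Hitting properties of a random string*, Electron. J. Probab. 7 (2002).

[NQ] D. Nualart, L. Quer-Sardanyons, *Gaussian density estimates for solutions to quasi-linear stochastic partial differential equations*, arXiv:0902.1849.

[T] F. Testard, *Polarité, points multiples et géométrie de certains processus gaussiens*, Publ. Lab. Statist. Probab., Toulouse (1986).

[X] Y. Xiao, *Hitting probabilities and polar sets for fractional Brownian motion*, Stochastics Stochastics Rep. 66 (1999).
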